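\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\hcal}{\mathcal H}
\newcommand{\lcal}{\mathcal L}
\newcommand{\ccal}{\mathcal C}
\newcommand{\scal}{\mathcal S}
\newcommand{\tcal}{\mathcal T}
\newcommand{\bcal}{\mathcal B}
\newcommand{\fcal}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\centerline{\Large\bf THE ORDER OF CONVERGENCE OF BERGMAN GEODESICS}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

We study how many derivatives converge when a Monge-Amp\`ere geodesic of K\"ahler metrics is approximated by Bergman geodesics. Song and Zelditch proved $C^2$ convergence for toric metrics, first on $\CP^1$ \cite{SZ1} and then on all toric manifolds \cite{SZ2}. We show that in the toric case the convergence is $C^\infty$, with a complete asymptotic expansion. It is natural to expect the same for every smooth geodesic, but this is false. For a smooth geodesic on any polarized manifold the convergence is always $C^4$, and beyond that it is governed by a Lyapunov exponent. On $\CP^1$ we also treat arbitrary endpoints, for which the geodesic need not be smooth.

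Let $L\to X$ be an ample line bundle over a compact complex manifold of dimension $n$. Fix a hermitian metric $h$ on $L$ with curvature form $\omega>0$, and let
$$\hcal=\{\varphi\in C^\infty(X):\ \omega+\ddbar\varphi>0\},\qquad M=[0,1]\times X.$$
Any $\varphi_0,\varphi_1\in\hcal$ are joined by a unique weak geodesic $\varphi\in C^{1,1}(M)$ \cite{Ch,CTW}. We write $h_t=he^{-\varphi_t}$ and $\omega_t=\omega+\ddbar\varphi_t$. The geodesic is called {\it smooth} if $\varphi\in C^\infty(M)$ and $\omega_t>0$ for all $t$. It then satisfies $\ddot\varphi=|\partial\dot\varphi|^2_{\omega_t}$.

On $H^0(X,L^N)$ consider the inner products
$$H_t(S,S')=\int_X(S,S')_{h_t^N}\,\frac{\omega_t^n}{n!}.$$
Choose an $H_0$-orthonormal basis $\{S_j\}$ with $H_1(S_j,S_k)=e^{-E_j}\delta_{jk}$. The geodesic $G_t$ of inner products from $H_0$ to $H_1$ has the orthonormal basis $\{e^{tE_j/2}S_j\}$, and the Bergman geodesic is
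\begin{equation}\label{phiN}
\varphi_N(t,z)=\frac1N\log\Big(\Big(\frac{2\pi}N\Big)^n\sum_je^{tE_j}|S_j(z)|^2_{h^N}\Big).
\end{equation}
The factor $(2\pi/N)^n$ only adds a constant tending to $0$.

Convergence of $\varphi_N$ to $\varphi$ was established by Phong-Sturm \cite{PS}, and Berndtsson \cite{B} obtained the $C^0$ rate $\log N/N$ for adjoint bundles. To our knowledge, convergence in $C^2$ has been proved only in the presence of a torus action. In the toric case \cite{SZ2} gives the rate $N^{-1/3+\eta}$ in $C^2(M)$ and an expansion away from the divisor at infinity, and leaves open whether there is a global expansion. Feng \cite{Fe} obtained a complete expansion for invariant metrics on principally polarized abelian varieties. For general smooth geodesics, $H_t$ and $G_t$ are compared to leading order in \cite{CS,Fi}. The initial value problem, for analytic data and short times, is studied in \cite{DZ}.

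Given a smooth geodesic, let $\Phi_s$ be the flow of the Hamiltonian vector field $\xi$ defined by $\iota_\xi\omega_0=\frac12d\dot\varphi_0$, and put
$$\lambda=\lim_{|s|\to\infty}\frac1{|s|}\log\sup_X\|d\Phi_s\|,\qquad \gamma_*=\frac\pi\lambda\in(0,\infty].$$
Our main result is the following.

\begin{theorem}\label{main}
Let $\varphi$ be a smooth geodesic. Then $\gamma_*>2$. For $0\le2j<\gamma_*$ there are functions $\psi_j$, of class $C^\mu(M)$ for all $\mu<\gamma_*-2j$, such that for every integer $k\geq0$ and every $0<\gamma<\gamma_*$,
\begin{equation}\label{expansion}
\Big\|\varphi_N-\varphi-\sum_{j:\ 2j+k<\gamma}\frac{\psi_j}{N^{j+1}}\Big\|_{C^k(M)}\le C\,N^{-1-(\gamma-k)/2}.
\end{equation}
Consequently $\varphi_N\to\varphi$ in $C^r(M)$ for every real $r<2+\pi/\lambda$. In particular, $\varphi_N\to\varphi$ in $C^4(M)$ and $\|\varphi_N-\varphi\|_{C^2(M)}=O(1/N)$.
\end{theorem}

Thus the curvature tensors converge along every smooth geodesic.

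\begin{corollary}\label{toric}
For toric metrics on a polarized toric manifold, $\varphi_N\sim\varphi+\sum_{j\ge0}N^{-j-1}\psi_j$ in $C^\infty([0,1]\times X)$.
\end{corollary}

The threshold in Theorem \ref{main} is sharp for every value of $\lambda$.

\begin{theorem}\label{sharp}
For each $\lambda\in(0,\pi/2)$ there is a smooth geodesic for $\mathcal O(1)\to\CP^1$ with exponent $\lambda$ such that $\varphi_N(\frac12,\cdot)$ is unbounded in $C^r(\CP^1)$ for every $r>2+\pi/\lambda$. Hence $C^4$ cannot be replaced in Theorem \ref{main} by any $C^{4,\alpha}$.
\end{theorem}

For general endpoints $\varphi$ need not be $C^2$, even on $\CP^1$ \cite{DL}, so $C^2$ convergence can fail. On $\CP^1$ we obtain convergence in every H\"older class below $C^{1,1}$.

\begin{theorem}\label{weak}
Let $\varphi_0,\varphi_1\in\hcal$ be arbitrary potentials for $\mathcal O(1)\to\CP^1$. For all $0\le\alpha<1$ and $\eta>0$,
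$$\|\varphi_N-\varphi\|_{C^{1,\alpha}([0,1]\times\CP^1)}\le C\,N^{-(1-\alpha)/2+\eta}.$$
\end{theorem}

The proof of Theorem \ref{main} does not use norming constants. As in Berndtsson's work \cite{B}, we regard a path of inner products as a metric on a vector bundle over a strip, so that geodesics are the flat metrics. We correct $H_t$ order by order by a Toeplitz operator and then perturb to an exactly flat metric, a scheme familiar from Donaldson's work on balanced metrics \cite{D2}. Each correction solves a Poisson equation on the leaves of the Monge-Amp\`ere foliation. The Green function of a leaf decays like $e^{-\pi|s|}$, while $\mu$ transverse derivatives cost $e^{\mu\lambda|s|}$. This explains the number $\pi/\lambda$. A related resonance at a hyperbolic fixed point was used by Hu \cite{H} to obstruct smoothness of the geodesic itself.

\section{Preliminaries}

Until Section \ref{weaksec}, $\varphi$ is a smooth geodesic. We write $v=\dot\varphi$, $\omega_t=ig_{j\bar k}dz^j\wedge d\bar z^k$, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $Z=g^{j\bar k}v_{\bar k}\partial_j$. Throughout, $N$ is large.

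\subsection{The Monge-Amp\`ere foliation}

We recall some facts from \cite{S,D1}. Let $\Sigma=\{\tau=t+is:0\le t\le1\}$. The kernel of $\omega+\ddbar\varphi$ on $\Sigma\times X$ is spanned by $W=\partial_\tau-\frac12Z$ and $\bar W$. On functions of $(t,z)$ we have $2W=A-iB$, where the real vector fields $A=\partial_t-\Re Z$ and $B=\Im Z$ commute. The flow $F_t:X\to X$ of $A$ satisfies $F_t^*\omega_t=\omega_0$, and the leaves are the graphs of the holomorphic maps $\tau\mapsto F_t(\Phi_sx)$. In the {\it straightened coordinates} $(t,x)\mapsto(t,F_tx)$ we have $A=\partial_t$ and $B=\xi$. The Laplacian of the leaves is
$$\lcal=4W\bar W=A^2+B^2.$$

The next argument resembles one used for adapted complex structures by Lempert-Sz\H oke \cite{LS}.

\begin{lemma}\label{lyap}
$\lambda<\pi/2$.
\end{lemma}

\begin{proof}
For $y\in T_xX$ put $y(\tau)=d(F_t\circ\Phi_s)y$. Its $(1,0)$ part is holomorphic in $\tau$, and $\omega_t(y(\tau),y'(\tau))$ is constant.

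Fix a unit vector $y$ and $s_0\in\mathbf R$. Choose a symplectic basis $e_1=y,\dots,e_n,f_1,\dots,f_n$ such that the $e_j(is_0)$ are mutually orthogonal. The $e_j(\tau)$ span a Lagrangian subspace, so they form a complex basis. Thus $f_j=\sum m_{jk}e_k$ with $m_{jk}$ holomorphic. Pairing with the $e_l$ shows that $\Im m=\Gamma^{-1}$, where $\Gamma$ is the Gram matrix of the $e_j(\tau)$. Hence $u=(\Gamma^{-1})_{11}$ is positive and harmonic, and $u\ge|y(\tau)|^{-2}$ with equality at $\tau=is_0$.

The maps $F_t$ have bounded distortion, so $u(t+is)/u(is)$ lies between two positive constants depending only on $\varphi$. Therefore $w(s)=\int_0^1u(t+is)\sin\pi t\,dt$ satisfies
$$w''=\pi^2w-\pi\big(u(is)+u(1+is)\big)\le\nu^2w$$
for a constant $0<\nu<\pi$ depending only on $\varphi$. The function $q=w'/w$ is defined on all of $\mathbf R$ and satisfies $q'\le\nu^2-q^2$. This forces $|q|\le\nu$, since otherwise $q$ would blow up in one time direction. So $|d\Phi_{s_0}y|^{-2}=u(is_0)\ge ce^{-\nu|s_0|}u(0)\geq ce^{-\nu|s_0|}$, and $2\lambda\le\nu$.
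\end{proof}

We write $\Lambda$ for any product of the operators $A$ and $B$, and $Y^k$ for any product of $k$ smooth vector fields on $M$ tangent to $X$. The bracket of $A$ or $B$ with a field tangent to $X$ is again tangent to $X$. So any product of these operators is a combination of terms $Y^{k}\Lambda$, with no increase in the number of $Y$'s.

For non-integer $\mu>0$, let $\ccal^\mu$ be the algebra of functions $f$ such that every $\Lambda f(t,\cdot)$ is bounded in $C^\mu(X)$, uniformly in $t$. Then $\ccal^\mu\subset C^\mu(M)$, and $Y^k\ccal^\mu\subset\ccal^{\mu-k}$ for $k<\mu$.

\begin{lemma}\label{green}
If $\mu<\gamma_*$ and $f\in\ccal^\mu$, then $\lcal u=f$ has a unique solution $u\in\ccal^\mu$ vanishing at $t=0,1$.
\end{lemma}

\begin{proof}
Choose $\lambda'>\lambda$ with $\mu\lambda'<\pi$. We first note that
\begin{equation}\label{growth}
\|g\circ\Phi_s\|_{C^\mu}\le Ce^{\mu\lambda'|s|}\|g\|_{C^\mu}.
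\end{equation}
Indeed, take $s_0$ with $\|d\Phi_{\pm s_0}\|\le e^{\lambda's_0}$. Then $\sup|\nabla^k(g\circ\Phi_{\pm s_0})|\le e^{k\lambda's_0}\sup|\nabla^kg|+C_k\|g\|_{C^{k-1}}$. Iteration and induction on $k$ give (\ref{growth}) for integers, and interpolation gives it for $\mu$.

The Dirichlet Green function $\mathsf G(t,t',s)$ of $\Sigma$ has a logarithmic singularity and is $O(e^{-\pi|s|})$ at infinity. In straightened coordinates set
$$u(t,x)=\int_\Sigma\mathsf G(t,t',s)f(t',\Phi_sx)\,dt'ds.$$
This solves the equation on each leaf. By (\ref{growth}) it is bounded in $C^\mu(X)$, and so is each $\xi^qu$, because $\xi$ commutes with the integral. The equation $\partial_t^2u=f-\xi^2u$ bounds the derivatives of even order in $t$, and those of odd order follow by interpolation. Uniqueness is the maximum principle for bounded harmonic functions on $\Sigma$.
\end{proof}

\begin{lemma}\label{smooth}
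There are linear operators $f\mapsto f^\eps\in C^\infty(M)$, acting on each slice $\{t\}\times X$ separately, such that for $f\in\ccal^\mu$ and $0<\eps<1$,
$$|Y^k\Lambda(f^\eps-f)|\le C\eps^{\mu-k}\quad(k<\mu),\qquad|Y^k\Lambda f^\eps|\le C\eps^{\mu-k}\quad(k>\mu).$$
\end{lemma}

\begin{proof}
The standard smoothing operators $J_\eps$ on $X$ satisfy these estimates when $\Lambda=1$. For $\chi\in C_c^\infty(\mathbf R)$ define, in straightened coordinates, $J^\chi=\int\chi(s)\Phi_s^*J_\eps\Phi_{-s}^*\,ds$. Then $J^\chi-\int\chi$ satisfies the first estimate and $J^\chi$ the second, again when $\Lambda=1$. Moreover $[\partial_t,J^\chi]=0$ and $[\xi,J^\chi]=-J^{\chi'}$. Since $\int\chi'=0$, we may take $f^\eps=J^\chi f$ for any $\chi$ of integral $1$.
\end{proof}

\subsection{Toeplitz operators}

Fix $0<\delta<\frac12$ and put $\hbar=1/N$, $\eps=N^{-\delta}$. For $\mu\in\mathbf R$, let $\scal^\mu$ be the space of $N$-dependent smooth functions on $M$ with
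$$|Y^k\Lambda f|\le C\eps^{\mu-k}\quad\text{for all }Y^k\text{ and }\Lambda.$$
The operator $\hbar^jY^{2j}$ maps $\scal^\mu$ to $\scal^{\mu+j(1/\delta-2)}$, so series of such terms have asymptotic sums in the usual sense.

Let $\Pi$ be the Bergman projection of $H_t$ and let $T(f)=\Pi f\Pi$. Operator norms refer to $H_t$, and all estimates are uniform in $t$. For fixed smooth functions one has $\|T(f)\|\to\sup|f|$ and $T(f)T(g)\sim\sum\hbar^jT(C_j(f,g))$ \cite{BMS}. By \cite[Theorem 0.3]{MM2}, in our normalization,
\begin{equation}\label{C12}
C_0(f,g)=fg,\qquad C_1(f,g)=-g^{j\bar k}\partial_jf\,\partial_{\bar k}g,\qquad C_2(v,v)=\tfrac12|\nabla^{2,0}v|^2+\operatorname{Ric}(Z,\bar Z).
\end{equation}
We need this calculus for $\scal^\mu$. Similar symbol classes are treated in \cite{O}, but we include a proof of the version used here.

\begin{lemma}\label{product}
$C_j$ has order at most $j$ in each argument. If $f\in\scal^\mu$, $g\in\scal^{\mu'}$, and $f\star g\in\scal^{\mu+\mu'}$ is an asymptotic sum of $\sum\hbar^jC_j(f,g)$, then $\|T(f)T(g)-T(f\star g)\|=O(N^{-\infty})$.
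\end{lemma}

\begin{proof}
For a holomorphic section $S$, let $\nabla^kS$ be its $k$-th covariant derivative of type $(1,0)$. It is a symmetric tensor, and Cauchy estimates on balls of radius $N^{-1/2}$ give $\|\nabla^kS\|\le CN^{k/2}\|S\|$. Commuting derivatives,
$$\nabla_{\bar l}\nabla^k_{j_1\dots j_k}S=-N\sum_ig_{j_i\bar l}\nabla^{k-1}_{j_1\dots\widehat{j_i}\dots j_k}S+\sum_{i<k}r_{k,i}*\nabla^iS,$$
where the tensors $r_{k,i}$ are independent of $N$ and $*$ denotes contractions. For $\Box=\bar\partial^*\bar\partial$ and a symmetric tensor $p$, it follows that
\begin{equation}\label{box}
(\hbar\Box-k)(p\cdot\nabla^kS)=k\operatorname{div}p\cdot\nabla^{k-1}S+\hbar\Big(\nabla^2p*\nabla^kS+\nabla p*\nabla^{k+1}S+\sum_{i<k}\nabla(p*r_{k,i}*\nabla^iS)\Big).
\end{equation}

A {\it term of level $w$} will mean an expression $\hbar^ap(g)\cdot\nabla^kS$ with $0\le k\le a$ and $w=2a-k$, where $p$ is a linear differential operator of order $\le w$ independent of $N$. Its $L^2$ norm is $O(\eps^{\mu'}(\hbar^{1/2}/\eps)^w\|S\|)$. By (\ref{box}), $\hbar\Box-k$ maps such a term to a sum of terms of higher level. Since $k\le w$, the polynomial
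$$Q(x)=\prod_{w<m}\prod_{k=0}^w(x-k)=x^mq(x),\qquad q(0)\ne0,$$
has the property that $Q(\hbar\Box)(gS)$ is a finite sum of terms of level $\ge m$.

Put $u=q(\hbar\Box)(gS)/q(0)$, so that $\Pi u=T(g)S$. The nonzero spectrum of $\hbar\Box$ lies in $[\frac12,\infty)$ by the Bochner-Kodaira inequality. Hence $\|u-\Pi u\|\le C\|Q(\hbar\Box)(gS)\|$, and
\begin{equation}\label{TgS}
T(g)S=\sum_{2a-k<m}\hbar^ap_{a,k}(g)\cdot\nabla^kS+O_{L^2}\big(\eps^{\mu'}(\hbar^{1/2}/\eps)^m\|S\|\big).
\end{equation}
Integration by parts gives $\Pi(fp\cdot\nabla^kS)=(-1)^kT(\operatorname{div}^k(fp))S$. Multiplying (\ref{TgS}) by $f$ and projecting therefore expands $T(f)T(g)$ to any order. The coefficient of $\hbar^a$ has total order $\le2a$, and order $\le a$ in $f$. For $2a<m$ it equals $C_a(f,g)$, by uniqueness of the expansion for fixed functions. Taking adjoints gives $C_a(f,g)=\overline{C_a(\bar g,\bar f)}$, so the order in $g$ is also $\le a$.
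\end{proof}

Regard $H_t$ as a metric on the trivial bundle $\Sigma\times H^0(X,L^N)$. Differentiating the integral gives $H^{-1}\dot H=T(\beta)$ with $\beta=-Nv+\Delta v$. On endomorphisms depending only on $t$, the Chern connection acts by $DR=\frac12(\dot R+[T(\beta),R])$ and $\bar DR=\frac12\dot R$. Its curvature is $\Theta=\frac14\partial_tT(\beta)$. Differentiating $H(T(f)S,S')$ gives the exact formulae
\begin{equation}\label{exact}
2\bar DT(f)=T(\dot f+\beta f)-T(\beta)T(f),\qquad2DT(f)=T(\dot f+\beta f)-T(f)T(\beta).
\end{equation}

The {\it covariant derivatives} of $R$ are its images under products of $D$ and $\bar D$, including $R$ itself. We call $R$ {\it negligible} if they are all $O(N^{-\infty})$. Let $\tcal^\mu$ be the space of operators $T(f)+R$ with $f\in\scal^\mu$ and $R$ negligible; we call $f$ the symbol.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item $\tcal^\mu\tcal^{\mu'}\subset\tcal^{\mu+\mu'}$, and symbols multiply by $\star$. If $b\in\scal^0$ and $b\ge c>0$, then $T(b)^{-1}\in\tcal^0$, with symbol the formal $\star$-inverse of $b$.
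\item $D$ and $\bar D$ preserve $\tcal^\mu$. They act on symbols by $W+\sum_{j\ge1}\hbar^jL_j$ and its conjugate, where $L_j$ is a differential operator along $X$ of order $\le2j$. In particular, all covariant derivatives of an element of $\tcal^\mu$ are $O(\eps^\mu)$.
\item $\Theta\in\tcal^0$, with symbol $\sum\hbar^j\kappa_j$, where the $\kappa_j\in C^\infty(M)$ are independent of $N$ and $\kappa_0=\frac18|\nabla^{2,0}v|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{exact}), each covariant derivative of $T(f)$ is bounded by a power of $N$. An operator $R$ with this property and with $\|R\|=O(N^{-\infty})$ is negligible. Indeed, $D+\bar D$ is the ordinary $t$-derivative in a parallel unitary frame, so interpolation bounds $(D+\bar D)^kR$, while $D-\bar D=\frac12[T(\beta),\cdot\,]$. Thus (1) follows from Lemma \ref{product} and the usual parametrix construction.

By (\ref{C12}) and (\ref{exact}), the symbol of $2DT(f)$ is
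$$\dot f-Zf+\sum_{j\ge1}\hbar^j\big(C_{j+1}(f,v)-C_j(f,\Delta v)\big).$$
Since $j+1\le2j$, this proves (2).

The symbol of $4\Theta$ is $\dot\beta+\beta^2-\beta\star\beta$. The coefficient of $N$ in it is $|\partial v|^2-\dot v=0$. The constant term is
$$\Delta|\partial v|^2-|\partial\bar\partial v|^2-2\Re\langle\partial v,\partial\Delta v\rangle-C_2(v,v),$$
which equals $\frac12|\nabla^{2,0}v|^2$ by Bochner's formula and (\ref{C12}).
\end{proof}

For an $H_t$-orthonormal basis $\{S_j^t\}$, define the function $\bcal(R)=(2\pi\hbar)^n\sum_j(RS^t_j,S^t_j)_{h_t^N}$ on $M$. The Tian-Yau-Zelditch expansion with parameters \cite{Z,MM1} states that $\rho:=\bcal(1)\sim1+\sum_{j\ge1}\hbar^j\rho_j$ in $C^\infty(M)$.

\begin{lemma}\label{berezin}
\begin{enumerate}
\item If the covariant derivatives of $R$ of order $\le k$ have norm at most $1$, then $\|\bcal(R)\|_{C^k(M)}\le C_kN^{k/2}$.
\item If $f\in\scal^\mu$, then $\bcal(T(f))\in\scal^\mu$ and $\bcal(T(f))\sim f+\sum_{j\ge1}\hbar^jI_jf$, where $I_j$ is a differential operator along $X$ of order $\le2j$.
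\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near a point $p\in\Sigma\times X$, choose a frame of $L$, holomorphic in $(\tau,z)$, in which $h_t=e^{-\phi}$ with $\phi(p)=0$ and $d\phi(p)=0$. Derivatives of order $k$ of $e^{\pm N\phi}$ at $p$ are $O(N^{k/2})$. Evaluation at $z$, multiplied by $(2\pi\hbar)^{n/2}$, is a holomorphic section $e$ of the dual of our bundle, pulled back to this neighborhood. We have
$$\|e\|^2=\rho e^{N\phi},\qquad\bcal(R)=e^{-N\phi}\langle e\circ R,e\rangle.$$
It suffices to show that the covariant derivatives of $e$ of order $k$ are $O(N^{k/2})$ at $p$.

By Lemma \ref{calculus}, the curvature and its derivatives are bounded. So a derivative of $e$ containing a $(0,1)$ factor is a bounded combination of $(1,0)$ derivatives of lower order. For $|\alpha|=k$ it follows that $\partial^\alpha\bar\partial^\alpha\|e\|^2$ equals $\|\nabla^\alpha e\|^2$ plus terms bounded by products of two derivatives of order $<k$. Since $\partial^\alpha\bar\partial^\alpha\|e\|^2=O(N^k)$ at $p$, the claim follows by induction.

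(2) Apply (\ref{TgS}) to each $S_j^t$ and use $(2\pi\hbar)^n\sum_j(\nabla^kS^t_j,S^t_j)=\nabla^k\rho$. This gives the expansion with remainders estimated in $L^1(X)$, uniformly in $t$. So $\bcal(T(f))$ differs from an asymptotic sum by a function which is $O(N^{-\infty})$ in $L^1$. By (1), each derivative of this function is bounded by a power of $N$. Interpolation shows that it is $O(N^{-\infty})$ in $C^\infty(M)$.
\end{proof}

\section{Asymptotics of the geodesic of inner products}

Define $U_N(t)$ by $G_t=H_t(U_N^{-1}\cdot,\cdot)$. Then
\begin{equation}\label{reduction}
N(\varphi_N-\varphi)=\log\bcal(U_N).
\end{equation}
The following description of $U_N$ is the main step in the proof of Theorem \ref{main}. Fix a non-integer $\gamma\in(0,\gamma_*)$ and put $J=\lfloor\gamma/2\rfloor$.

\begin{theorem}\label{tech}
There are real functions $b_j\in\ccal^{\gamma-2j}$, $0\le j\le J$, independent of $N$, $\gamma$ and $\delta$, with the following properties. The function $b_0$ is positive, and
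\begin{equation}\label{b0}
\lcal\log b_0=\tfrac12|\nabla^{2,0}v|^2,\qquad b_0|_{t=0,1}=1.
\end{equation}
Put $b^\eps=\sum_{j\le J}\hbar^jb_j^\eps$, where $b_0^\eps$ stands for $1+(b_0-1)^\eps$. Then every covariant derivative of $U_N-T(b^\eps)$ is $O(\eps^\gamma)$.
\end{theorem}

We solve the flatness equation first formally, then approximately, and then exactly.

\subsection{The formal solution}

For positive $U$, the metric $H(U^{-1}\cdot,\cdot)$ has curvature $\Theta-\bar D(DU\,U^{-1})=\fcal(U)U^{-1}$, where
$$\fcal(U)=\Theta U-\bar DDU+DU\,U^{-1}\bar DU$$
is self-adjoint. If $U$ has the real symbol $\sum\hbar^ib_i$, then by Lemma \ref{calculus} the symbol of $\fcal(U)$ is a real series $\sum\hbar^j\fcal_j(b)$.

Each $\fcal_j$ is a polynomial, with coefficients in $C^\infty(M)$, in $1/b_0$ and the quantities $Y^k\Lambda b_i$. Give $Y^k\Lambda b_i$ the {\it weight} $2i+k$, give $1/b_0$ weight $0$, and let weights add in products. By Lemmas \ref{product} and \ref{calculus}, every monomial of $\fcal_j$ has weight $\le2j$. The leading term is
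$$\fcal_0=b_0\big(\kappa_0-\tfrac14\lcal\log b_0\big).$$
For $j\ge1$, $b_j$ enters $\fcal_j$ only through the linearization of $\fcal_0$. So, if $\fcal_0=0$, then
$$\fcal_j=-\tfrac14b_0\,\lcal(b_j/b_0)+\fcal_j'(b_0,\dots,b_{j-1}),$$
where $\fcal_j'$ has weight $\le2j$.

Lemma \ref{green} solves (\ref{b0}) with $\log b_0\in\ccal^\gamma$. Suppose that $j\le J$ and that $b_i\in\ccal^{\gamma-2i}$ has been found for $i<j$. Then $\fcal'_j\in\ccal^{\gamma-2j}$, so Lemma \ref{green} gives a unique $b_j\in\ccal^{\gamma-2j}$ with $\fcal_j=0$ and $b_j|_{t=0,1}=0$. By uniqueness, $b_j$ does not depend on $\gamma$. We set $b_i=0$ for $i>J$.

\subsection{The approximate solution}

\begin{lemma}\label{weight}
Let $P$ be a polynomial as above, of weight $\le w$ with $w$ an integer. If $w<\gamma$, then $P(b)\in\ccal^{\gamma-w}$ and $P(b^\eps)-P(b)=O(\eps^{\gamma-w})$. If $w>\gamma$, then $P(b^\eps)=O(\eps^{\gamma-w})$.
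\end{lemma}

Here $P(b^\eps)$ means that each $b_i$ is replaced by $b_i^\eps$.

\begin{proof}
By Lemma \ref{smooth}, a factor of weight $w_l<\gamma$ is bounded and changes by $O(\eps^{\gamma-w_l})$ under smoothing. A smoothed factor of weight $w_l>\gamma$ is $O(\eps^{\gamma-w_l})$. Also $b_0^\eps\geq c>0$. This gives the first claim. The second follows from $\sum_l(w_l-\gamma)_+\le(w-\gamma)_+$.
\end{proof}

Apply this to $Y^k\Lambda\fcal_j$, which has weight $\le2j+k$. Since $\fcal_j(b)=0$ for $2j<\gamma$, we find $\fcal_j(b^\eps)\in\scal^{\gamma-2j}$ for every $j$. Hence $\hbar^j\fcal_j(b^\eps)\in\scal^{\gamma+j(1/\delta-2)}$.

Now $b^\eps\in\scal^0$ is bounded below by a positive constant and equals $1$ at $t=0,1$. So $U=T(b^\eps)$ defines a metric $\tilde H=H(U^{-1}\cdot,\cdot)$ with the same endpoints as $H$, and its curvature is
\begin{equation}\label{almost}
\fcal(U)U^{-1}\in\tcal^\gamma.
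\end{equation}

\subsection{Completion of the proof of Theorem \ref{tech}}

\begin{lemma}\label{flat}
For each $k$ there are $c_k,C_k>0$, independent of the dimension, with the following property. Let $\tilde H_t$, $0\le t\le1$, be a smooth path of inner products on a finite dimensional space. Suppose that the covariant derivatives of order $\le k+2$ of its curvature $\tilde\Theta$ have norm at most $\eta\le c_k$. Then the geodesic with the same endpoints is $\tilde H((1+R)\cdot,\cdot)$, where the covariant derivatives of $R$ of order $\le k$ have norm at most $C_k\eta$.
\end{lemma}

\begin{proof}
All derivatives and norms in this proof refer to $\tilde H$. Choose a unitary frame over $\Sigma$ which is parallel along the line $t=0$ and along each segment $s=\mathrm{const}$. In this frame the connection is $d+\mathfrak a\,ds$, with $\mathfrak a|_{t=0}=0$ and $\partial_t\mathfrak a=2i\tilde\Theta$. By induction on the order, $\mathfrak a$ and $\tilde\Theta$ are $O(\eta)$ in $C^{k+2}(\Sigma)$.

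The metric $\tilde H((1+R)\cdot,\cdot)$ is flat when $\tilde\Theta+\bar D((1+R)^{-1}DR)=0$. With $D_s=\partial_s+[\mathfrak a,\cdot\,]$, this is the equation
$$(\partial_t^2+D_s^2)R=-4\tilde\Theta-2(R\tilde\Theta+\tilde\Theta R)+4\bar DR\,(1+R)^{-1}DR$$
for a hermitian matrix function $R$.

The inverse of the Dirichlet Laplacian on $\Sigma$ is bounded from $C^{k,1/2}$ to $C^{k+2,1/2}$. The same bound holds for matrix functions in operator norm, as one sees by composing with linear functionals of norm one. Apart from $-4\tilde\Theta$, the equation differs from Laplace's equation by terms with Lipschitz constant $O(\eta)$ on a ball of radius $O(\eta)$ in $C^{k+2,1/2}$. So the contraction principle gives a unique solution in such a ball with $R|_{\partial\Sigma}=0$.

Translation in $s$ changes the frame only by a constant unitary matrix. By uniqueness, the flat metric we have found is independent of $s$. It is therefore the geodesic joining the endpoints.
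\end{proof}

The Chern connections of $\tilde H$ and $H$ differ by $DU\,U^{-1}\in\tcal^0$, and the two norms are uniformly equivalent. So the statement that all covariant derivatives of an operator are $O(\eps^\gamma)$ has the same meaning for both metrics. By (\ref{almost}) and Lemma \ref{flat}, $U_N=(1+R)^{-1}U$, where all covariant derivatives of $R$ are $O(\eps^\gamma)$. This proves Theorem \ref{tech}. \qed

\section{Proof of the main theorem}

The inequality $\gamma_*>2$ is Lemma \ref{lyap}. Given $\gamma<\gamma_*$, choose a non-integer $\gamma'\in(\gamma,\gamma_*)$ and $\delta<\frac12$ with $\delta\gamma'\ge\gamma/2$. Apply Theorem \ref{tech} with $\gamma'$ in place of $\gamma$. By Lemma \ref{berezin}(1),
$$\|\bcal(U_N)-\bcal(T(b^\eps))\|_{C^k(M)}\le C\eps^{\gamma'}N^{k/2}\quad\text{for all }k.$$
The function $\bcal(T(b^\eps))\in\scal^0$ is bounded below by a positive constant and has $C^k$ norm $O(N^{k/2})$. So the same estimate holds for the difference of the logarithms.

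By Lemma \ref{berezin}(2),
$$\log\bcal(T(b^\eps))\sim\sum_j\hbar^jd_j(b^\eps),$$
where $d_0=\log b_0$ and, for $j\ge1$, $d_j$ is a polynomial of weight $\le2j$. For $2j<\gamma'$ put $\psi_j=d_j(b)\in\ccal^{\gamma'-2j}$; it does not depend on $\gamma'$. Any derivative of order $k$ on $M$ is a combination of operators $Y^l\Lambda$ with $l\le k$. Hence Lemma \ref{weight}, whose proof applies equally to $d_0$, gives
$$\|d_j(b^\eps)-\psi_j\|_{C^k}\le C\eps^{\gamma'-2j-k}\quad(2j+k<\gamma'),\qquad\|d_j(b^\eps)\|_{C^k}\le C\eps^{\gamma'-2j-k}\quad(2j+k>\gamma').$$
Since $\hbar^j\eps^{\gamma'-2j-k}\le\eps^{\gamma'}N^{k/2}\le N^{-(\gamma-k)/2}$, it follows from (\ref{reduction}) that
$$\Big\|N(\varphi_N-\varphi)-\sum_{2j+k<\gamma'}\hbar^j\psi_j\Big\|_{C^k(M)}\le CN^{-(\gamma-k)/2}.$$
The terms with $2j+k\ge\gamma$ can be absorbed in the right side. This proves (\ref{expansion}).

Finally, let $r<2+\gamma_*$. Increasing $r$ if necessary, choose $0<\gamma<\gamma_*$ with $\gamma+1<r<\gamma+2$. For $k=\lfloor r\rfloor$ and $k=\lfloor r\rfloor+1$ the sum in (\ref{expansion}) is empty. Interpolation gives $\|\varphi_N-\varphi\|_{C^r}\le CN^{-1+(r-\gamma)/2}\to0$. \qed

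\begin{proof}[Proof of Corollary \ref{toric}]
By Guan \cite{G}, the geodesic is smooth and its symplectic potential is affine in $t$. Thus $\dot\varphi_0$ is a smooth function of the moment map. Hence $\Phi_s(x)=\exp(s\,\vartheta(x))\cdot x$ for a smooth map $\vartheta$ from $X$ to the Lie algebra of the compact torus. So $\|d\Phi_s\|=O(1+|s|)$ and $\gamma_*=\infty$.
\end{proof}

\section{Sharpness on $\CP^1$}

We prove Theorem \ref{sharp} by constructing a geodesic for which $\psi_0=\log b_0$ is no smoother than Theorem \ref{main} asserts. It is convenient to use the time interval $[-T,T]$, where $T=\lambda/2<\pi/4$, and to arrange that the flow has exponent $1$. Rescaling to $[0,1]$ gives exponent $\lambda$ and preserves (\ref{b0}). Thus $\gamma_*=\pi/(2T)$.

\subsection{Construction of the geodesic}

On the unit sphere consider the Euler top
$$\dot x_1=x_1x_3,\qquad\dot x_2=-x_2x_3,\qquad\dot x_3=x_2^2-x_1^2.$$
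It is the Hamiltonian system of $E=x_1x_2$. The level $\Gamma=\{E=0\}$ consists of two saddles, with eigenvalues $\pm1$, and four separatrices. The flow $\Phi$ and the stereographic coordinate $z=(x_1+ix_2)/(1+x_3)\in\CP^1$ extend holomorphically to the complex quadric $\sum x_j^2=1$. Put $F_t=z\circ\Phi_{-it}$ where this is defined. Then $F_t(\Phi_sx)$ is holomorphic in $\tau=t+is$.

With $w=s-it$, one separatrix is $x=(\operatorname{sech}w,0,-\tanh w)$, on which $z=e^w$. The symmetries $(-x_1,-x_2,x_3)$ and $(x_2,x_1,-x_3)$ of the flow act by $z\mapsto-z$ and $z\mapsto i/z$, and give the other three. So for $|t|\le T$ the map $F_t$ is defined near $\Gamma$. It is injective on $\Gamma$, where it rotates the real axis by $-t$ and the imaginary axis by $t$.

The variation $\delta x=(0,\cosh w,0)$ solves the linearized equation along our separatrix and gives $\delta z=iz\cosh^2w$. Hence
\begin{equation}\label{jac}
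\Im\big(\overline{\partial_sz}\;\delta z\big)=\tfrac12|z|^2(1+\cosh2s\,\cos2t)>0.
\end{equation}
At the saddles the Jacobian of $F_t$ is proportional to $\cos2t>0$. By compactness, there is $E_0>0$ such that $F_t$ embeds $\{|E|\le E_0\}$ in $\CP^1$ for all $|t|\le T$. Pushing forward the area form gives a geodesic near $F_t(\Gamma)$. We now complete it in each of the four complementary sectors.

Consider the sector $-t<\arg z<\pi/2+t$. The others are treated in the same way, with $E$ and $t$ reversed in sign where $E<0$. For $0<E\le E_0$, the image under $F_t$ of the closed orbit of energy $E$ bounds a disc $D_{t,E}$ in the sector. Its boundary moves inwards with nonzero speed as $E$ increases. It moves outwards as $t$ increases, because $\partial_tz=-i\partial_sz$. So, for fixed $E$, $t$ is a harmonic function on the ring $\overline{D_{T,E}}\setminus D_{-T,E}$.

Continue the two families $D_E^\pm=D_{\pm T,E}$ smoothly to an interval $0<E<E_1$. We require that the boundaries keep moving inwards with nonzero speed, that $\overline{D_E^-}\subset D_E^+$, and that
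$$D_E^\pm=\{|z-z_0|^2<c_\pm(E_1-E)\}\quad\text{for $E$ near $E_1$}.$$
To achieve this, first contract $D^-$ to a small round disc while $D^+$ moves very slowly. Then contract $D^+$ to a concentric round disc while $D^-$ moves very slowly, and finish by homotheties.

Let $u_E$ be the harmonic function on $\overline{D_E^+}\setminus D_E^-$ with boundary values $\pm T$. It depends smoothly on $E$. It has no critical points, as a conformal map to a round annulus shows. The harmonic function $\partial_Eu_E$ is positive on the boundary, hence everywhere. Therefore, for each $t$, the curves $\{u_E=t\}$ foliate the sector minus $z_0$, and they define a function $E(t,z)$. Put
$$W=\partial_\tau+q\,\partial_z,\qquad q(t,z)=\frac1{2\partial_zu_E(z)}\Big|_{E=E(t,z)}.$$
This field is tangent to the holomorphic curves $\tau=u_E+iu_E^*+i\,\mathrm{const}$, where $u_E^*$ is the conjugate function. For $E\le E_0$ these are the leaves we started with. Near $z_0$ we have $u_E=a\log(|z-z_0|^2/(E_1-E))+a'$ with constants $a>0$ and $a'$. So $q=(z-z_0)/2a$ and $E=E_1-|z-z_0|^2e^{(a'-t)/a}$ are smooth there.

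Define $A$ and $B$ by $2W=A-iB$ as before. Let $\omega_t$ be the area form for which $B$ is the Hamiltonian field of $E(t,\cdot)$. Near $F_t(\Gamma)$ it is the form already constructed, and near $z_0$ it is a constant multiple of the Euclidean form. So it is smooth and positive on $\CP^1$. It is invariant under the holonomy of the foliation, because $A$ and $B$ commute and preserve $E$. Scale it to have area $2\pi$.

Pulling back $\omega_t$ along the leaves gives a closed $2$-form $\Omega$ on the product of the strip and $\CP^1$. It has type $(1,1)$, since its kernel is complex. Choose smooth potentials $\varphi_t$ for $\omega_t$. Then $\Omega-\omega-\ddbar\varphi$ is a closed $(1,1)$-form vanishing on the fibres. Since $\CP^1$ has no holomorphic $1$-forms, it equals $c(t)\,i\,d\tau\wedge d\bar\tau$, and we remove it by adding a function of $t$ to $\varphi$. As $\Omega^2=0$, $\varphi$ is a smooth geodesic.

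The uniform growth rate of the derivative of a flow on a compact manifold is the supremum of the top Lyapunov exponents of its ergodic measures \cite{Sc}. Here these measures are carried by closed orbits, four centres and two saddles. Only the saddles have a nonzero exponent, so the growth rate is $1$.

\subsection{The singularity of $\psi_0$}

\begin{lemma}\label{singular}
$\psi_0|_{t=0}$ is not of class $C^\mu$ near $z=0$ for any $\mu>\gamma_*$.
\end{lemma}

\begin{proof}
Write $\omega_t=g\,i\,dz\wedge d\bar z$. Holonomy invariance gives $W\log g=-\partial_zq$, and $[W,\bar W]=0$ gives $\bar Wq=0$. Hence
$$\lcal\log g=4|\partial_{\bar z}q|^2=|\nabla^{2,0}v|^2.$$
By (\ref{b0}), $2\psi_0-\log g$ is harmonic on each leaf. On the leaf $z=e^w$, the product of $g$ and (\ref{jac}) is constant. Therefore $2\psi_0+\ell$ is harmonic there, where $\ell(t,s)=\log(1+\cosh2s\,\cos2t)$.

Since $\psi_0$ is bounded and vanishes at $t=\pm T$, the Poisson formula for the strip gives
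$$p(s):=2\psi_0(0,e^s)=\big(\mathsf P*\ell(T,\cdot)\big)(s)-\ell(0,s),\qquad\mathsf P(s)=\frac1{2T\cosh(\pi s/2T)}.$$
The same formula holds for $2\psi_0(0,-e^s)$. Define $\theta>0$ by $\cosh\theta=1/\cos2T$. Then
$$\partial_s^2\ell(T,s)=\operatorname{sech}^2(s+\tfrac\theta2)+\operatorname{sech}^2(s-\tfrac\theta2),\qquad\partial_s^2\ell(0,s)=2\operatorname{sech}^2s.$$
The two-sided Laplace transforms of $\operatorname{sech}^2s$ and $\mathsf P$ are $\pi\zeta/\sin(\pi\zeta/2)$ and $1/\cos T\zeta$. So for $|\Re\zeta|<2$,
\begin{equation}\label{laplace}
\int_{\mathbf R}p''(s)e^{-\zeta s}ds=\frac{2\pi\zeta}{\sin(\pi\zeta/2)}\Big(\frac{\cosh(\theta\zeta/2)}{\cos T\zeta}-1\Big).
\end{equation}
The right side has a pole at $\zeta=\gamma_*$, which is double if $\gamma_*$ is an even integer.

Suppose that $\psi_0(0,\cdot)$ is $C^\mu$ near $0$ for a non-integer $\mu>\gamma_*$. It is even on the real axis, so $p(s)=\sum_{2k<\mu}c_ke^{2ks}+O(e^{\mu s})$ as $s\to-\infty$. For $0<\Re\zeta<2$, the left side of (\ref{laplace}) equals $\zeta^2\int(p-c_0)e^{-\zeta s}ds$. It therefore continues to $0<\Re\zeta<\mu$ with at most simple poles at even integers. This is a contradiction.
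\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that $\varphi_N$ is bounded in $C^r(\CP^1)$ at the middle time, for some $r>2+\gamma_*$. At that time put $u_N=N(\varphi_N-\varphi)$, so that $\|u_N\|_{C^r}\le CN$. Choose a non-integer $\gamma<\gamma_*$ so close to $\gamma_*$ that $r\gamma/(\gamma+2)>\gamma_*$. By (\ref{expansion}),
$$u_N=\sum_{j\le J}N^{-j}\psi_j+O(N^{-\gamma/2})$$
uniformly. Choose $c_1,\dots,c_{J+1}$ with $\sum c_l=1$ and $\sum c_ll^{-j}=0$ for $1\le j\le J$. Then $w_N=\sum c_lu_{lN}$ satisfies
$$\|w_N-\psi_0\|_{C^0}\le CN^{-\gamma/2},\qquad\|w_N\|_{C^r}\le CN.$$
By interpolation, $\|w_{2N}-w_N\|_{C^\mu}\le CN^{\mu/r-(1-\mu/r)\gamma/2}$. The exponent is negative for $\mu<r\gamma/(\gamma+2)$. Summing over dyadic $N$, we find that $\psi_0\in C^\mu$ for some $\mu>\gamma_*$. This contradicts Lemma \ref{singular}.
\end{proof}

\section{Arbitrary endpoints on $\CP^1$}\label{weaksec}

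Now $X=\CP^1$, $\Delta$ is the Laplacian of the fixed form $\omega$, and $\varphi$ is only known to be $C^{1,1}$. Put
$$K_t=\sum_je^{tE_j}|S_j|^2_{h^N},$$
and note that $|E_j|\le CN$. We bound the second derivatives of $\log K_t$ in time and in space separately.

We use the Legendre transforms $P_a=\inf_{t}(\varphi_t-at)$, whose relation to geodesics and their quantization is developed in \cite{DR,DLR}. By Kiselman's minimum principle they are $\omega$-plurisubharmonic, and they are uniformly bounded for bounded $a$. We may therefore use the H\"ormander and Ohsawa-Takegoshi estimates for $h^Ne^{-NP_a}$ with constants independent of $N$: apply them to the weight $(N-N_0)P_a$, with $N_0$ fixed and large. Since $P_a\le\varphi_0$ and $P_a\le\varphi_1-a$,
\begin{equation}\label{Pa}
H_0(S,S)+e^{Na}H_1(S,S)\le C\int_X|S|^2_{h^N}e^{-NP_a}\,\omega.
\end{equation}

\subsection{The $C^0$ estimate and time derivatives}

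The first lemma is a form of the estimate in \cite{B}.

\begin{lemma}\label{C0}
$c\,e^{N\varphi_t}\le K_t\le C_0Ne^{N\varphi_t}$.
\end{lemma}

\begin{proof}
The function $\varphi_N$ is $\omega$-plurisubharmonic on $\Sigma\times X$, with boundary values $\varphi_i+O(1/N)$. So the upper bound follows from the maximum principle.

Given $(t,z)$, take $a=\dot\varphi_t(z)$. By convexity in $t$, $P_a(z)=\varphi_t(z)-at$. The Ohsawa-Takegoshi theorem gives $S$ with $|S(z)|^2_{h^N}=e^{NP_a(z)}$ for which (\ref{Pa}) is bounded. By H\"older's inequality, $G_t(S,S)\le H_0(S,S)^{1-t}H_1(S,S)^t\le Ce^{-Nat}$. Now use $K_t(z)\ge|S(z)|_{h^N}^2/G_t(S,S)$.
\end{proof}

\begin{lemma}\label{time}
For every $\eta\in(0,\frac12)$, $0\le\partial_t^2\varphi_N\le CN^{2\eta}$ on $M$.
\end{lemma}

\begin{proof}
Fix $z$. Let $\mathbb P_t$ be the probability measure giving the value $E_j$ the mass $e^{tE_j}|S_j(z)|_{h^N}^2/K_t(z)$. Then $N\partial_t^2\varphi_N$ is its variance. As $|E_j|\le CN$, it suffices to prove
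\begin{equation}\label{tails}
\mathbb P_t\big(|E-N\dot\varphi_t(z)|>3N^{1/2+\eta}\big)=O(N^{-\infty}).
\end{equation}
By the symmetry $t\mapsto1-t$, we need only consider the lower tail.

Put $\sigma=N^{-1/2}$. If $t\ge\sigma$, then Lemma \ref{C0} and the $C^{1,1}$ bound show that the mean of $e^{-\sigma(E-N\dot\varphi_t)}$ is
$$e^{\sigma N\dot\varphi_t}K_{t-\sigma}/K_t\le CN.$$
Markov's inequality gives the required bound.

If $t\le\sigma$, we use $\mathbb P_t(E<x)\le\mathbb P_0(E<x)$ and $N|\dot\varphi_t-\dot\varphi_0|\le CN^{1/2}$. Put $a=\dot\varphi_0(z)-N^{-1/2+\eta}$. On a ball about $z$ of radius $cN^{-1/2+\eta}$ we have $\dot\varphi_0\ge a$, and hence $P_a=\varphi_0$. Let $\chi$ be a cut-off function supported in this ball and equal to $1$ on the ball of half the radius.

Let $e$ be the Bergman kernel of $H_0$ at $z$, normalized to have norm $1$. Then $\mathbb P_0(\{j\})=|H_0(e,S_j)|^2$, and $e$ is $O(N^{-\infty})$ outside the smaller ball \cite{MM1}. Solve $\bar\partial r=e\,\bar\partial\chi$ with $\int|r|_{h^N}^2e^{-NP_a}\omega=O(N^{-\infty})$, and put $S=\chi e-r$. Then $e-S$ has $H_0$-norm $O(N^{-\infty})$, and $H_1(S,S)\le Ce^{-Na}$ by (\ref{Pa}). Consequently
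$$\mathbb P_0(E<x)\le2e^xH_1(S,S)+O(N^{-\infty})\le Ce^{x-Na}+O(N^{-\infty}).$$
Taking $x=Na-N^{1/2}$ completes the proof of (\ref{tails}).
\end{proof}

\subsection{Space derivatives}

The inner product $G_t$ is not given by an integral over $X$, but $uH_0+H_1$ is, for every $u>0$. Its Bergman density is $K^u=\sum_j|S_j|_{h^N}^2/(u+e^{-E_j})$. The classical integral formula for fractional powers gives, for $0<t<1$,
\begin{equation}\label{mix}
K_t=c_t\int_0^\infty u^{1-t}K^u\,\frac{du}u,\qquad c_t=\frac{\sin\pi t}\pi.
\end{equation}

\begin{lemma}\label{division}
$|\Delta\log K^u|\le CN$, uniformly in $u$.
\end{lemma}

\begin{proof}
After a rotation we may work at $z=0$, regarding sections as polynomials of degree $\le N$. Put $Q=uH_0+H_1$, and let $k(z)$ be its Bergman kernel on the diagonal in this trivialization. Then
$$\partial_z\partial_{\bar z}\log k(0)=\frac1{k(0)}\sup\{|S'(0)|^2:\ S(0)=0,\ Q(S,S)\le1\}.$$
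If $S(0)=0$, then $\tilde S=S/z$ is again a section. On $|z|\ge N^{-1/2}$ we have $|\tilde S|^2\le N|S|^2$. On $|z|\le2N^{-1/2}$, the weight of $H_i$ is comparable to the squared modulus of a holomorphic function, for $i=0,1$. By subharmonicity, the $H_i$-integral of $|\tilde S|^2$ over $|z|\le N^{-1/2}$ is bounded by a constant times that over $N^{-1/2}\le|z|\le2N^{-1/2}$.

Thus $H_i(\tilde S,\tilde S)\le CNH_i(S,S)$, and the same inequality holds for $Q$. So $|S'(0)|^2=|\tilde S(0)|^2\le CNk(0)Q(S,S)$.
\end{proof}

\begin{lemma}\label{space}
$|\Delta\varphi_N|\le C\log N$ on $M$.
\end{lemma}

\begin{proof}
The lower bound holds because $\varphi_N$ is $\omega$-plurisubharmonic. By continuity we may assume $0<t<1$. Define $f_u$ by
$$u^{1-t}K^u=C_0Ne^{N\varphi_t-f_u}.$$
For $y>0$ we have $y^tu^{1-t}/(u+y)\le\min((y/u)^t,(u/y)^{1-t})$. Taking $y=e^{-E_j}$ and using Lemma \ref{C0},
\begin{equation}\label{fu}
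e^{-f_u}\le u^{1-t}K^u/K_t\le\min\big(1,\ (e^{CN}/u)^t,\ (ue^{CN})^{1-t}\big).
\end{equation}
In particular $f_u\ge0$ on $X$, and $|\Delta f_u|\le CN$ by Lemma \ref{division}. On a disc of radius $r$ about $z$, write $f_u$ as a harmonic function plus a Green potential. Harnack's gradient estimate gives $|\nabla f_u(z)|\le C(f_u(z)/r+Nr)$ for $r\le r_0$. Optimizing in $r$,
$$|\nabla f_u|^2\le C\big(N(1+f_u)+f_u^2\big).$$

Fix $z$, and let $\nu$ be the probability measure $c_tu^{1-t}K^u(z)K_t(z)^{-1}du/u$. By (\ref{mix}), $\Delta\log K_t$ is the $\nu$-mean of $\Delta\log K^u$ plus the $\nu$-variance of $\partial\log K^u=N\partial\varphi_t-\partial f_u$. Hence
$$\Delta\log K_t\le CN+C\int\big(N(1+f_u)+f_u^2\big)d\nu.$$
The set where $f_u\le8\log N$ contributes $O(N\log N)$. By Lemma \ref{C0}, $d\nu\le CNc_te^{-f_u}du/u$. So the remaining set contributes at most
$$Cc_t\int_0^\infty e^{-f_u/2}\frac{du}u\le Cc_t\Big(N+\frac1t+\frac1{1-t}\Big)\le CN,$$
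by (\ref{fu}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
By Lemmas \ref{time} and \ref{space}, $(\partial_t^2+\Delta)\varphi_N=O(N^{2\eta})$ on $M$ for every $\eta>0$. The boundary values of $\varphi_N$ are bounded in $C^\infty(X)$. The $W^{2,p}$ estimates for the Dirichlet problem give $\|\varphi_N-\varphi\|_{C^{1,\alpha'}(M)}\le CN^{2\eta}$ for every $\alpha'<1$. By Lemma \ref{C0}, $\|\varphi_N-\varphi\|_{C^0}\le C\log N/N$. Interpolating, with $\alpha'$ close to $1$ and $\eta$ small, proves the theorem.
\end{proof}

\subsection{Final remarks and questions}

\begin{itemize}
\item Theorems \ref{main} and \ref{sharp} do not decide the borderline case $r=2+\pi/\lambda$.

\item We have not proved Theorem \ref{weak} in higher dimension or higher genus. Up to the powers of $N$, the only step which uses $X=\CP^1$ is the division by $z$ in Lemma \ref{division}. Does that lemma hold on every polarized manifold? Second order estimates for the Bergman approximations of a single non-smooth potential are studied in \cite{BD}.

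\item For arbitrary endpoints on $\CP^1$, we do not know whether $\varphi_N$ is bounded in $C^{1,1}$, or whether the logarithm in Lemma \ref{space} is needed.
\end{itemize}

\begin{thebibliography}{CTW}
\small
\bibitem[B]{B} B. Berndtsson, {\it Positivity of direct image bundles and convexity on the space of K\"ahler metrics}, J. Differential Geom. 81 (2009).
\bibitem[BD]{BD} Z. B\l ocki and T. Darvas, {\it Sharp $C^{1,\bar1}$ estimates in K\"ahler quantization and non-pluripolar Radon measures}, arXiv:2602.03111.
\bibitem[BMS]{BMS} M. Bordemann, E. Meinrenken and M. Schlichenmaier, {\it Toeplitz quantization of K\"ahler manifolds and $gl(N)$, $N\to\infty$ limits}, Comm. Math. Phys. 165 (1994).
\bibitem[Ch]{Ch} X. X. Chen, {\it The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).
\bibitem[CS]{CS} X. X. Chen and S. Sun, {\it Space of K\"ahler metrics (V): K\"ahler quantization}, Progr. Math. 297 (2012).
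\bibitem[CTW]{CTW} J. Chu, V. Tosatti and B. Weinkove, {\it On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017).
\bibitem[DL]{DL} T. Darvas and L. Lempert, {\it Weak geodesics in the space of K\"ahler metrics}, Math. Res. Lett. 19 (2012).
\bibitem[DLR]{DLR} T. Darvas, C. H. Lu and Y. A. Rubinstein, {\it Quantization in geometric pluripotential theory}, Comm. Pure Appl. Math. 73 (2020).
\bibitem[DR]{DR} T. Darvas and Y. A. Rubinstein, {\it Kiselman's principle, the Dirichlet problem for the Monge-Amp\`ere equation, and rooftop obstacle problems}, J. Math. Soc. Japan 68 (2016).
\bibitem[DZ]{DZ} A. Deleporte and S. Zelditch, {\it Real-analytic geodesics in the Mabuchi space of K\"ahler metrics and quantization}, arXiv:2210.00763.
\bibitem[D1]{D1} S. K. Donaldson, {\it Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics}, Amer. Math. Soc. Transl. Ser. 2, 196 (1999).
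\bibitem[D2]{D2} S. K. Donaldson, {\it Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).
\bibitem[Fe]{Fe} R. Feng, {\it Bergman metrics and geodesics in the space of K\"ahler metrics on principally polarized Abelian varieties}, arXiv:0910.2311.
\bibitem[Fi]{Fi} S. Finski, {\it Toeplitz operators, submultiplicative filtrations and weighted Bergman kernels}, arXiv:2411.05566.
\bibitem[G]{G} D. Guan, {\it On modified Mabuchi functional and Mabuchi moduli space of K\"ahler metrics on toric bundles}, Math. Res. Lett. 6 (1999).
\bibitem[H]{H} J. Hu, {\it An obstacle for higher regularity of geodesics in the space of K\"ahler potentials}, arXiv:1808.03498.
\bibitem[LS]{LS} L. Lempert and R. Sz\H oke, {\it Global solutions of the homogeneous complex Monge-Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. 290 (1991).
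\bibitem[MM1]{MM1} X. Ma and G. Marinescu, {\it Holomorphic Morse inequalities and Bergman kernels}, Progr. Math. 254 (2007).
\bibitem[MM2]{MM2} X. Ma and G. Marinescu, {\it Berezin-Toeplitz quantization on K\"ahler manifolds}, J. Reine Angew. Math. 662 (2012); arXiv:1009.4405.
\bibitem[O]{O} I. Oltman, {\it An exotic calculus of Berezin-Toeplitz operators}, arXiv:2207.09596.
\bibitem[PS]{PS} D. H. Phong and J. Sturm, {\it The Monge-Amp\`ere operator and geodesics in the space of K\"ahler potentials}, Invent. Math. 166 (2006).
\bibitem[Sc]{Sc} S. J. Schreiber, {\it On growth rates of subadditive functions for semiflows}, J. Differential Equations 148 (1998).
\bibitem[S]{S} S. Semmes, {\it Complex Monge-Amp\`ere and symplectic manifolds}, Amer. J. Math. 114 (1992).
\bibitem[SZ1]{SZ1} J. Song and S. Zelditch, {\it Convergence of Bergman geodesics on $\CP^1$}, arXiv:math/0703517.
\bibitem[SZ2]{SZ2} J. Song and S. Zelditch, {\it Bergman metrics and geodesics in the space of K\"ahler metrics on toric varieties}, Anal. PDE 3 (2010).
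\bibitem[Z]{Z} S. Zelditch, {\it Szeg\H o kernels and a theorem of Tian}, Internat. Math. Res. Notices 1998.
\end{thebibliography}

\end{document}
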